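\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fol}{Fol}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}

\title{$C^\infty$ instability of closed leaves with negative Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
This article proves that on every closed 3-manifold, the smooth cooriented foliations having a closed leaf of negative Euler characteristic are nowhere dense in the $C^\infty$ topology. Earlier theorems of Bonatti--Firmo and Tsuboi remove such leaves by perturbations that are only $C^0$-small on the tangent planes. It follows that a $C^\infty$-open and dense set of taut foliations on a closed orientable hyperbolic 3-manifold have no invariant transverse measure. An example also shows that Zhang's modulo 2 count of Klein-bottle leaves does not extend to tori.
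\end{abstract}

\section{Introduction}\label{sec:intro}

Bonatti and Firmo \cite{BF} showed that the closed leaves of genus at least $2$ of a smooth foliation on a 3-manifold can be perturbed away, and Tsuboi \cite{Tsuboi} showed that such leaves are not $C^1$-stable. In terms of tangent plane fields both are $C^0$ approximation theorems, and this is the form in which they are used in recent work \cite{Zung,Yazdi}. In the opposite direction, Zhang \cite{Zhang} found Klein-bottle leaves that no smooth deformation through taut foliations can remove. The purpose of this article is to show that leaves of negative Euler characteristic can be removed while controlling all derivatives.

Let $Y$ be a closed smooth 3-manifold, orientable or not. Let $\Fol(Y)$ be the space of smooth cooriented 2-dimensional foliations on $Y$, with the topology of $C^\infty$ convergence of tangent plane fields.

\begin{Definition}
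A closed leaf is called hyperbolic if its Euler characteristic is negative. Following \cite{Zhang}, a closed leaf whose linear holonomy is non-trivial is called nondegenerate.
\end{Definition}

\begin{Theorem}\label{thm:main}
There is an open and dense subset of $\Fol(Y)$ whose elements have no hyperbolic closed leaf.
\end{Theorem}

No assumption is made on tautness, on the holonomy, or on the orientability of the leaves. The condition on the Euler characteristic cannot be relaxed: sphere leaves persist by Reeb stability, and every foliation of $S^3$ has a torus leaf \cite{Novikov}.

A foliation is \emph{taut} if every point lies on a closed transversal, and \emph{hypertaut} if it has no nonzero holonomy-invariant transverse measure. The monopole Floer invariants of \cite{ZhangMon} and the Liouville structures of \cite{Massoni,BM} are defined for hypertaut foliations. The first corollary says that this is the typical case. For the corresponding $C^0$ approximation, see \cite[lemma 7]{Zung}.

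\begin{Corollary}\label{cor:hypertaut}
If $Y$ is a closed orientable hyperbolic 3-manifold, the hypertaut foliations are open and dense among the taut foliations in $\Fol(Y)$.
\end{Corollary}

\begin{Corollary}\label{cor:circle}
If $\Sigma$ is a closed surface with $\chi(\Sigma)<0$, the actions without finite orbits contain an open and dense subset of $\Hom(\pi_1(\Sigma),\Diff^\infty_+(S^1))$.
\end{Corollary}

It was asked in \cite{Zhang} whether the number of torus leaves in a given homology class, when they are all nondegenerate, is invariant modulo $2$ under deformations of oriented and cooriented taut foliations. Proposition \ref{prop:example} answers this question negatively.

The proof of theorem \ref{thm:main} writes the relation of a surface group as $bab^{-1}=wa$, where $w$ is a word in the remaining generators. After those generators are perturbed, one can solve the relation for $b$, but the resulting change of $b$ does not have compact support. The obstruction is a circle diffeomorphism, and the main point is that every small obstruction can be cancelled. For a leaf whose formal holonomy is non-abelian, this follows from the Nash--Moser theorem. When the holonomy lies in a flow, it follows from Herman's theorem, with a H\"older estimate. That estimate is strong enough to treat the remaining cases, including holonomy that is infinitely tangent to the identity.

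Several ingredients come from earlier work. The obstruction is a form of Mather's invariant \cite{Mather}. Changing it by fragments placed in different fundamental domains is the method of \cite{BCVW}, and Eynard-Bontemps and Militon \cite{EM} cancel it by small commutators. In the present setting the entries of the commutators must stay close to the given holonomy, and quantitative bounds are needed. The estimates near flat fixed points follow an idea of Sergeraert \cite{Sergeraert}, and the last step of the proof adapts a homological argument of Haefliger \cite{Haefliger}.

Section \ref{sec:local} translates the problem into one on intervals, and section \ref{sec:transition} cancels the obstruction. Section \ref{sec:proof} proves theorem \ref{thm:main} and its corollaries, using two lemmas whose proofs are in section \ref{sec:technical}. Section \ref{sec:example} contains the example for tori.

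\section{Local actions of surface groups}\label{sec:local}

All maps of intervals below are smooth with positive derivative, and convergence means $C^\infty$ convergence unless stated otherwise. Write $T_\theta(x)=x+\theta$, $[f,g]=fgf^{-1}g^{-1}$, and $\|\cdot\|_r$ for the $C^r$ norm. Vector fields on intervals are identified with functions, so that $f_*V=(f'V)\circ f^{-1}$. The chain rule and induction on $r$ give the standard estimate
\begin{equation}\label{eqn:composition}
\|f_n\cdots f_1-T_{\theta_1+\dots+\theta_n}\|_r\le C(r,M)\sum_i\|f_i-T_{\theta_i}\|_r,
\end{equation}
valid whenever the sum on the right is at most $M$.

Let $\Sigma$ be a closed connected surface with $m=-\chi(\Sigma)\ge1$. Splitting off a torus summand gives a \emph{standard presentation}
\begin{equation}\label{eqn:relation}
\pi_1(\Sigma)=\langle\, a,b,t_1,\dots,t_m\mid bab^{-1}=w(t)\,a\,\rangle,
\end{equation}
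where $w(t)=[t_1,t_2]\cdots[t_{m-1},t_m]$ if $\Sigma$ is orientable, and $w(t)=t_1^2\cdots t_m^2$ otherwise. For each nonzero $\xi\in H^1(\Sigma;\R)$ there is a standard presentation with $\xi(a)\ne0$. Indeed, any primitive class of the handle can serve as $a$, and sliding one foot of the handle along the orientation-preserving loop $t_i^2$ changes the class of $b$ by $\pm2t_i$ modulo $a$.

\begin{Definition}
A local action on an interval $I$ is a tuple $\rho=(a,b,t)$ of maps $I\to\R$ that satisfies the relation in \eqref{eqn:relation} wherever it is defined. A modification of $\rho$ supported in a compact set $K$ is a local action that equals $\rho$ outside $K$.
\end{Definition}

Two local actions can be spliced if they agree on an interval whose length is a large enough multiple of the displacements of the generators. A change of presentation replaces the generators by fixed words, so it affects domains and supports only by a bounded multiple of the displacements. Both operations will be used freely when there is room for them. For $\xi\in H^1(\Sigma;\R)$, the action $\gamma\mapsto T_{\xi(\gamma)}$ is called the \emph{translation action} of $\xi$.

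A \emph{fixed point} of $\rho$ is a point fixed by all generators. The \emph{multiplicity} of a map $f$ at a point is the order of vanishing of $f-\id$, and the multiplicity of $\rho$ is the least multiplicity of a generator. A fixed point is \emph{nondegenerate} if it has multiplicity $1$, and \emph{flat} if it has infinite multiplicity. The next two lemmas are standard.

\begin{Lemma}\label{lem:collar}
Let $L$ be a hyperbolic closed leaf of $\F_0$, and fix a collar $L\times\R$ with fibers transverse to $\F_0$. For every small $\delta>0$ there is an open neighborhood $\U$ of $\F_0$ with the following properties. The holonomy of $\F\in\U$ is a local action $\rho_\F$ on a fixed interval $I\supset[-2\delta,2\delta]$ in the base fiber, which depends continuously on $\F$. Its fixed points in $[-2\delta,2\delta]$ correspond to the closed leaves through this interval that are graphs over $L$. If modifications $\rho_n$ of $\rho_\F$ supported in $[-2\delta,2\delta]$ converge to $\rho_\F$, then for large $n$ they are the holonomies of foliations converging to $\F$.
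\end{Lemma}

\begin{proof}
Only the last statement needs proof. Write $L$ as the union of a disc, a band for each generator, and a second disc $\Delta$. Over each piece, $\F$ is a product on a part of the collar much thicker than $\delta$. Over the band of a generator $\gamma$, insert the linear isotopy from $\id$ to $\rho_\F(\gamma)^{-1}\rho_n(\gamma)$. Since $\rho_n$ satisfies the relation, the new foliation has trivial holonomy around $\partial\Delta$. Near $\partial\Delta$ it is therefore given by the level sets of $z+f_n$, where $z$ is the product coordinate over $\Delta$, and $f_n\to0$ with support in a fixed compact set. Extend it over $\Delta$ by cutting off $f_n$.
\end{proof}

Fix a Riemannian metric on $Y$.

\begin{Lemma}\label{lem:compactness}
Suppose $\F_n\to\F$, and $L_n$ is a closed leaf of $\F_n$ with area at most $A$. After passing to a subsequence, the $L_n$ are graphs over a closed leaf $L$ of $\F$ and converge smoothly to $L$.
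\end{Lemma}

\begin{proof}
The leaves have uniformly bounded geometry, so the $L_n$ have bounded intrinsic diameter. Let $L$ be the leaf of $\F$ through a limit of points of $L_n$. Finitely many disjoint discs in $L$, joined by a tree, lift to disjoint discs in $L_n$ for large $n$. Hence $L$ has finite area and is closed. By the diameter bound, $L_n$ lies in an arbitrarily thin collar of $L$ and is transverse to its fibers. A connected finite cover of $L$ embedded in $L\times\R$ is a graph.
\end{proof}

Let $f$ have finite multiplicity $k+1\ge1$ at $0$. By theorems of Sternberg \cite{Sternberg} and Takens \cite{Takens}, near $0$ it is the time-one map $\exp(X)$ of a smooth vector field $X$ vanishing to order $k+1$. The orientation-preserving formal diffeomorphisms commuting with the Taylor series of $f$ are the Taylor series of $\exp(sX)$, $s\in\R$. On either side of $0$, the \emph{time coordinate} $\tau=\int dx/X$ identifies a small interval with a half-line on which $f=T_1$. On a $\tau$-interval of bounded length, $x$ varies by a bounded factor. Since $\partial_\tau=X\partial_x$, converting a $C^r$ estimate on such an interval between the two coordinates costs only a fixed power of $|x|$.

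\section{Transition maps}\label{sec:transition}

Let $\D$ be the group of diffeomorphisms of $\R$ that commute with $T_1$. Let $c$ be a diffeomorphism of $\R$ without fixed points which equals $T_1$ outside a compact set. Then $H=\lim_{n\to\infty}c^nT_{-n}$ is the unique diffeomorphism with $HT_1=cH$ and $H=\id$ near $-\infty$. Near $+\infty$ it agrees with an element $\mu(c)\in\D$, the \emph{transition map} of $c$. The conjugacy that is the identity near $+\infty$ is $H\mu(c)^{-1}$.

If $c-T_1$ is small and supported in a fixed interval, then $H$ is locally a composition of a bounded number of copies of $c$ with translations, so $\|H-\id\|_r\le C\|c-T_1\|_r$. If $c$ consists of several perturbations of $T_1$ on well separated intervals, then $\mu(c)$ is the product of their transition maps, the leftmost acting first.

Let $\omega$ be the golden mean. The local linearization theorem of Arnold, Moser and Herman will be used in the following form (see \cite[Annexe]{Herman} and \cite{Bost}).

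\begin{Theorem}\label{thm:Herman}
For every $r$ there are $s$ and $C$ such that every $f\in\D$ with translation number $\omega$ and $\|f-T_\omega\|_s\le1/C$ equals $gT_\omega g^{-1}$ for some $g\in\D$ with $\|g-\id\|_r\le C\|f-T_\omega\|_s$. \qed
\end{Theorem}

The next lemma imposes no arithmetic condition on the translations.

\begin{Lemma}\label{lem:translation}
For every $B$ there is $\ell$, and then for every $r\ge1$ there are $s$ and $C$, with the following property. Suppose $t_i=T_{\xi_i}$, with $|\xi_i|\le B$ and $w(t)=\id$. If $E\in\D$ and $\epsilon=\|E-\id\|_s\le1/C$, then there is a tuple $\tilde t$, equal to $t$ outside $[0,\ell]$, such that
$$\mu(w(\tilde t)\,T_1)=E,\qquad\|\tilde t-t\|_r\le C\epsilon^{1/4}.$$
\end{Lemma}

\begin{proof}
Assume $\epsilon>0$. If $m\ge2$, write $\xi_i=\lambda_0e_i$, where $\max|e_i|=e_j=1$ for some $j$, and where $\sum e_i=0$ in the non-orientable case. Let $\theta_0=\lambda_0$ in the orientable case and $\theta_0=2\lambda_0$ otherwise. If $m=1$, then $t_1=\id$; let $\theta_0=0$.

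Call a map \emph{small} if its $C^r$ distance from $\id$ is $O(\epsilon^{1/4})$. Call $k[g,T_\theta]k^{-1}$ \emph{elementary} if $g,k\in\D$ are small and $\theta-\theta_0=O(\epsilon^{1/4})$. This class is preserved by inversion, since $[g,T_\theta]^{-1}=g[g^{-1},T_\theta]g^{-1}$, and by conjugation with arbitrary translations.

\emph{Step 1: $E$ is a translation times an elementary map.} Let $n=\lceil\epsilon^{-1/2}\rceil$, and choose $\theta$ with $|\theta-\theta_0|\le1/n$ and $n\theta\in\omega+\Z$. Choose $|\lambda|\le\epsilon$ such that $f=T_{-\lambda}ET_\theta$ has translation number $\theta$. By \eqref{eqn:composition}, $\|f^n-T_{n\theta}\|_s=O(\epsilon^{1/2})$. Theorem \ref{thm:Herman} gives a small $g$ with $f^n=gT_{n\theta}g^{-1}$. The map $g^{-1}fg$ commutes with $T_1$ and $T_\omega$, so it is a translation, necessarily $T_\theta$. Hence $E=T_\lambda[g,T_\theta]$.

\emph{Step 2: $T_\lambda$ is a product of two elementary maps.} Let $SU(1,1)$ act on the unit circle, identified with $\R/\Z$, and lift elements near the identity to $\D$. Let $G$ have diagonal entries $\cosh\sigma$ and off-diagonal entries $\sinh\sigma$. The upper left entry of $[G,T_\theta]$ is
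$$\cosh^2\sigma-e^{-2\pi i\theta}\sinh^2\sigma.$$
If $\pi\nu$ is its argument, then $[G,T_\theta]=T_\nu A$, where $A$ has real diagonal. Thus $A^{-1}=T_{1/2}AT_{-1/2}$, and in the product
$$T_{2\nu}=(T_\nu A)(A^{-1}T_\nu)$$
the second factor is conjugate to the first by a translation. Choose a new $\theta=\theta_0+O(\epsilon^{1/2})$ with $|\sin2\pi\theta|\ge\epsilon^{1/2}$. Then $|2\nu|=|\lambda|$ for some $\sigma=O(\epsilon^{1/4})$, which proves the claim.

\emph{Step 3: realization.} A small $g\in\D$ is a product of a bounded number of small maps, each supported modulo $\Z$ in an interval of length less than $1/3$. Since $[g_1g_2,T]=g_1[g_2,T]g_1^{-1}[g_1,T]$, and transition maps multiply, it suffices to realize $k[g,T_\theta]k^{-1}$ when $g$ has such a support. Let $g_0$ equal $g$ on one such interval and $\id$ elsewhere.

Suppose $m\ge2$. First replace $t_i$ by $\exp(e_iV)$, where $V=\lambda_0$ outside an interval of bounded length, and $V=\theta$ (or $\theta/2$ in the non-orientable case) on a long subinterval around the support of $g_0$. This keeps $w=\id$. In the orientable case, now compose the generator paired with $t_j$ with $g_0$ on the left. In the non-orientable case, conjugate $t_j$ by $g_0$, and then conjugate the whole tuple by a suitable bounded translation. In both cases $w$ becomes the product, in some order, of $g_0$ and $T_\theta g_0^{-1}T_{-\theta}$. Their supporting intervals either are disjoint or lie together in an interval of length less than $1$. So the transition map is the product, in some order, of their periodic extensions. It equals $[g,T_\theta]$ or $g^{-1}[g,T_\theta]g$.

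Suppose $m=1$. Then $T_\theta$ is small, and it can be cut off to a small map $h$, supported in an interval of length less than $1$, with
$$[g_0,T_\theta]=[g_0,h]=g_0^2\,(g_0^{-1}h)^2\,h^{-2}.$$
Let $\tilde t_1$ consist of integer translates of $h^{-1}$, $g_0^{-1}h$ and $g_0$, placed from left to right. The transition map is $[g,T_\theta]$.

Finally, let $k\in\D$ be small. Conjugate the whole tuple by a small compactly supported map that equals $k$ on a neighborhood of the support of $w$. This conjugates $wT_1$, and hence its transition map, by $k$. The number of intervals used and their lengths are bounded in terms of $B$ and $m$.
\end{proof}

\begin{Lemma}\label{lem:gluing}
For every $B$, every sufficiently large $\ell$, and every $r\ge1$, there are $s$ and $C$ with the following property. Let $\rho_0$ be a translation action with $a=T_1$ whose generators have displacement at most $B$. Let $\rho$ be a local action on $[0,3\ell]$ with $\epsilon=\|\rho-\rho_0\|_s\le1/C$. Then there is a local action $\tilde\rho$ which equals $\rho$ on $[0,\ell]$, equals $\rho_0$ on $[2\ell,3\ell]$, and satisfies $\|\tilde\rho-\rho_0\|_r\le C\epsilon^{1/4}$. The same holds with the two ends exchanged.
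\end{Lemma}

\begin{proof}
At a bounded distance to the right of $\ell$, use a cut-off function to change $a$ and the $t_i$ to their values in $\rho_0$. Extend $b$ to the right by the relation $ba=w(t)ab$, one fundamental domain of $a$ at a time. After a bounded number of steps, $b$ agrees with an element $b_1\in\D$ with $\|b_1-\rho_0(b)\|_s=O(\epsilon)$. Further to the right, apply lemma \ref{lem:translation} to $E=\rho_0(b)\,b_1^{-1}$, and continue $b$ as $Hb_1$, where $H$ conjugates $T_1$ to $w(\tilde t)T_1$. The relation holds, and eventually $b=Eb_1=\rho_0(b)$. For the other direction, use the conjugacy that is the identity near $+\infty$.
\end{proof}

Now suppose a local action has a fixed point of finite multiplicity $k+1$ at $0$. The coefficient of $x^{k+1}$, or the logarithm of the derivative if $k=0$, is a nonzero class in $H^1(\Sigma;\R)$. The presentation will always be chosen so that $a$ has multiplicity $k+1$. Then so does $c=w(t)a=bab^{-1}$. If $\tilde t$ is close to $t$ and equals $t$ outside a compact interval on one side of $0$, then $w(\tilde t)a$ has a transition map $\mu(\tilde t)$ in the time coordinate of $c$.

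\begin{Definition}
The fixed point is called flexible if on each side of $0$, and arbitrarily close to $0$, there is a compact interval $K$ with the following property. If $E_n\to\id$ in $\D$, then there are tuples $t^{(n)}\to t$, equal to $t$ outside $K$, with $\mu(t^{(n)})=E_n$ for large $n$.
\end{Definition}

If the action has the form $\gamma\mapsto\exp(\xi(\gamma)X)$ near $0$, then $0$ is flexible, by lemma \ref{lem:translation} and a diagonal argument in $r$.

\begin{Lemma}\label{lem:nonabelian}
A fixed point of finite multiplicity is flexible if the Taylor series of the generators do not all commute.
\end{Lemma}

\begin{proof}
Some $t_i$ does not commute formally with $a$. Otherwise the $t_i$ would lie in the formal flow of $a$, hence so would $w=[b,a]$. Its multiplicity exceeds $k+1$, so it would be formally trivial, and $b$ would lie in the formal flow too. Thus $g=[t_i,a]$ has finite multiplicity $l+1>k+1$ for some $i$.

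Work on one side of $0$, in the time coordinate of $c$, on a half-line corresponding to a sufficiently small neighborhood of $0$. Write $g(\tau)=\tau+v(\tau)$. As a function of $x$, one has $v=\int_x^{g(x)}dy/X(y)=x^{l-k}u(x)$, with $u$ smooth and $u(0)\ne0$. Therefore
\begin{equation}\label{eqn:logv}
\partial_\tau\log|v|=X(x)\Big(\frac{l-k}{x}+\frac{u'(x)}{u(x)}\Big)
\end{equation}
is smooth in $x$ up to $x=0$, and is nonzero for small $x\ne0$. Replacing $g$ by $g^{-1}$ if necessary, assume $g'(\tau)>1$. For a compactly supported vector field $V$ on the half-line, let $PV=\sum_nV(\cdot+n)\in C^\infty(\R/\Z)$.

\emph{Step 1: the fields $P(V-g_*V)$ are dense in $C^\infty(\R/\Z)$.} Suppose a periodic distribution $\Lambda$ annihilates all $V-g_*V$. Let $\kappa$ be the value of \eqref{eqn:logv} at $x=0$. As the integer $n$ tends to the end of the half-line, $v(n)\to0$ and $v(\tau+n)/v(n)\to e^{\kappa\tau}$ smoothly on compact sets. By periodicity, $\Lambda$ is invariant under push-forward of vector fields by $\tau\mapsto\tau+v(\tau+n)$. Dividing this identity by $v(n)$ and taking the limit gives
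$$\Lambda\big(e^{2\kappa\tau}(e^{-\kappa\tau}V)'\big)=0$$
for all compactly supported $V$. Thus $e^{2\kappa\tau}\Lambda$ is constant. Since $\Lambda$ is periodic, it is itself constant. But $\int g_*V=\int(g')^2V$ and $g'>1$, so $\Lambda=0$.

\emph{Step 2: a family of invertible operators.} Choose a compactly supported function $\psi$ on the half-line with $P\psi=1$. For a map $G$ near $g$ and $Z\in C^r(\R/\Z)$, let $L_GZ=PG_*(\psi Z)$. On the support of $\psi$ one has $G'\ge\lambda$ for a fixed $\lambda>1$. The terms of $(L_GZ)^{(r)}$ that contain $Z^{(r)}$ are bounded by $N\lambda^{1-r}\|Z^{(r)}\|_0$, with $N$ independent of $r$. The other terms are bounded by multiples of $(1+\|G\|_{r-j+1})\|Z\|_j$ with $j<r$. By interpolation, there is $r_0$ such that the Lasota--Yorke type inequality
\begin{equation}\label{eqn:LY}
\|L_GZ\|_r\le\tfrac12\|Z\|_r+C_r(1+\|G\|_{r+1})\|Z\|_0
\end{equation}
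holds for all $r\ge r_0$. It shows that $1-sL_G$ is semi-Fredholm on $C^r$ for all $s\in[0,1]$, so $1-L_G$ is Fredholm of index $0$.

By step 1, there are $V_1,\dots,V_d$ such that the $P(V_i-g_*V_i)$ form a basis of a complement to the range of $1-L_g$ in $C^{r_0}$. Choose continuous functionals $\Lambda_1,\dots,\Lambda_d$ on $C^0$ that are independent on the kernel, and put
$$QZ=\psi Z+\sum_i\Lambda_i(Z)V_i,\qquad A_G=P(1-G_*)Q.$$
Then $A_G$ differs from $1-L_G$ by an operator of finite rank, and $A_g$ is injective on $C^{r_0}$.

For $G$ near $g$ one has $\|Z\|_0\le C\|A_GZ\|_{r_0+1}$ on $C^{r_0+1}$. Otherwise there are $G_n\to g$ and $Z_n$ with $\|Z_n\|_0=1$ and $\|A_{G_n}Z_n\|_{r_0+1}\to0$. By \eqref{eqn:LY} the $Z_n$ are bounded in $C^{r_0+1}$, so a subsequence converges in $C^{r_0}$ to a nonzero element of $\ker A_g$, which is impossible. Hence $A_G$ is injective of index $0$, and so invertible, on every $C^r$ with $r>r_0$. Using \eqref{eqn:LY} again,
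$$\|A_G^{-1}Z\|_r\le C_r\big(\|Z\|_r+(1+\|G\|_{r+1})\|Z\|_{r_0+1}\big).$$
The inverses are thus tame, and they are continuous by the resolvent identity. By \cite[theorem II.3.1.1]{Hamilton} they form a smooth tame family.

\emph{Step 3: the derivative of $\mu$.} Let $K$ be a large compact interval, and consider the tuples $\tilde t$ near $t$ with $\tilde t-t$ supported in $K$. The map $\tilde t\mapsto\mu(\tilde t)$ is given by finitely many compositions and inversions, so it is a smooth tame map between open sets of tame Fr\'echet spaces. Let $\tilde c=w(\tilde t)a$, and let $H$ be its conjugacy. Differentiating $HT_1=\tilde cH$ shows that a variation $W\circ\tilde c$ of $\tilde c$ produces the variation $\mu'\cdot PH^{-1}_*W$ of $\mu$.

Each $t_j$ occurs twice in $w$. Varying it therefore gives $W=V\mp(\phi_j)_*V$, where $V$ is an arbitrary field supported well inside $K$, and $\phi_j$ is a word in $\tilde t$. Explicitly, a factor $[y,z]$ of $w$ preceded by the word $p$ gives the conjugates of $z$ and $zy^{-1}z^{-1}$ by $py$, with the minus sign. A factor $y^2$ preceded by $p$ gives $pyp^{-1}$, with the plus sign. By induction on the factors, the $\phi_j$ generate the free group on the $t_j$.

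Moreover $PH_*^{-1}(V-\tilde c_*V)=0$. So the word $g$ can be written in $\tilde c$ and the $\phi_j$, and these identities can be added in a telescoping sum. The signs cancel because $g$ is a commutator. With $G=H^{-1}g(\tilde t)H$, the result is
$$d\mu_{\tilde t}(S_{\tilde t}V)=\mu'\cdot P(V-G_*V),$$
where each component of $S_{\tilde t}V$ is a finite signed sum of push-forwards of $H_*V$ by fixed words. Only fields $V$ in the range of $Q$ are needed. Taking $\psi$ and the $V_i$ far out on the half-line, and then $K$ large, ensures that all these push-forwards are supported in $K$. Thus $Z\mapsto S_{\tilde t}QA_G^{-1}(Z/\mu')$ is a smooth tame family of right inverses of $d\mu$. By the Nash--Moser theorem \cite[theorem III.1.1.3]{Hamilton}, a smooth tame map with such a family has a continuous local right inverse. This proves the lemma.
\end{proof}

\section{Proof of theorem \ref{thm:main}}\label{sec:proof}

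Let $c$ have multiplicity $k+1$ at $0$. If $k=0$, then for $\tilde c$ near $c$ let $\Phi(\tilde c)$ be the derivative of $\tilde c$ at its fixed point near $0$. If $k\ge1$, every $\tilde c$ of multiplicity $k+1$ at $0$ is formally conjugate to some $x+\alpha x^{k+1}+\beta x^{2k+1}$; let $\Phi(\tilde c)=\beta/\alpha^2$. The latter is a conjugacy invariant and a rational function of the $(2k+1)$-jet. In both cases, adding $sx^{2k+1}$ to $c$ changes $\Phi$ by a nonzero multiple of $s$.

The proofs of the next two lemmas are postponed to section \ref{sec:technical}.

\begin{Lemma}\label{lem:conjugacy}
Suppose $c_n\to c$ and $\Phi(c_n)=\Phi(c)$, where $c_n$ has multiplicity $k+1$ at $0$ if $k\ge1$. Then on a fixed neighborhood of $0$ there are maps $h_n\to\id$ with $h_nc=c_nh_n$ for large $n$. If $k\ge1$, then $h_n(0)=0$.
\end{Lemma}

In the second lemma $h>0$ is a parameter tending to $0$. The notation $O(h^j)$ refers to every $C^r$ norm, with constants depending on $r$, and $O(h^\infty)$ means $O(h^j)$ for all $j$.

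\begin{Lemma}\label{lem:slow}
Suppose that $a-\id=O(h)$, $|a-\id|\ge h/C$, and $c-a=O(h^2)$ on a fixed open interval $I$. Suppose that $ba=cb$ and $b-\id=O(h)$ on a fixed subinterval. Then $b$ extends, with these two properties, to any larger compact subinterval of $I$. On a fixed interval where $a$ and $c$ are the same translation, $b$ differs from a translation by $O(h^\infty)$.
\end{Lemma}

The first step of the proof lowers the multiplicity of a fixed point that is not flat.

\begin{Proposition}\label{prop:finite}
Let $0$ be a fixed point of $\rho$ of finite multiplicity $k+1$, and let $J$ be a sufficiently small compact neighborhood of $0$. Then $\rho$ is a limit of modifications supported in $J$ with the following property. If $k=0$, they have no fixed point in $J$. If $k\ge1$, their only fixed point in $J$ is $0$, with multiplicity between $1$ and $k$.
\end{Proposition}

\begin{proof}
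\emph{Step 1: reduction to the flexible case.} By lemma \ref{lem:nonabelian}, only the case of commuting Taylor series has to be considered. Write $a=\exp(X)$. There is a class $\xi$ with $\xi(a)=1$ such that $\rho$ has the same Taylor series as $\rho_0(\gamma)=\exp(\xi(\gamma)X)$. In the time coordinate of $a$, the action $\rho_0$ is a translation action. On a $\tau$-interval of bounded length at distance $|x|$ from $0$, one has $\rho-\rho_0=O(|x|^\infty)$. Apply lemma \ref{lem:gluing} on such an interval on each side, keeping $\rho$ outside and $\rho_0$ inside. For each $r$, the change is smaller than any power of $|x|$ in the $C^r$ norm of the time coordinate, hence also in that of the original coordinate. The new action has the same Taylor series and no new fixed point, and $0$ is flexible for it.

So assume $0$ is flexible, with intervals $K_\pm\subset J$. Choose a cut-off function $\psi$ equal to $1$ near $0$, whose support is separated from $K_\pm$ by many fundamental domains of $c=w(t)a$. For a tuple $p$ of polynomials put
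$$\Psi(p)=\Phi\big(w(t+\psi p)\,a\big)-\Phi(c).$$

\emph{Step 2: small zeros of $\Psi$.} Recall that the commutator of two maps of the form $x+O(x^{j})$, $j\ge2$, is $x+O(x^{2j})$, and that the commutator of two maps fixing $0$ is $x+O(x^2)$.

Suppose $\Sigma$ is orientable. Let $\mathcal P$ be the space of tuples with entries in the span of $x^k,\dots,x^{2k+2}$, and let $\mathcal P_0$ consist of those with no $x^k$ terms. The function $\Psi$ is defined and smooth near $0\in\mathcal P$. It vanishes on $\mathcal P_0$, because there $w=x+O(x^{2k+2})$ and $\Phi(a)=\Phi(c)$. At points of $\mathcal P_0$, the derivative of $\Psi$ in the direction of adding $x^k$ to $t_2$ is a rational function of the $(2k+2)$-jets of the $t_i$. This rational function is not identically zero. Indeed, for the jets $t_1=x+x^{k+2}$, $t_2=x+\epsilon x^k$, and $t_i=x$ for $i>2$, one finds
$$w=x+\epsilon\big(2x^{2k+1}+O(x^{2k+2})\big)+O(\epsilon^2).$$
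Therefore $\Psi$ takes both signs in every ball around $0$. Since $\mathcal P_0$ has codimension $m\ge2$, its complement in the ball is connected. Hence $\Psi$ has zeros $p_n\to0$ outside $\mathcal P_0$.

Suppose $\Sigma$ is non-orientable. Take $p=(\epsilon x^{2k}+sx^{2k+1},0,\dots,0)$. Then $\partial\Psi/\partial s\ne0$ at the origin, so $\Psi$ has zeros $p_n\to0$ with $\epsilon\ne0$.

\emph{Step 3: solving for $b$.} Let $c_n=w(t+\psi p_n)a$, and take $h_n$ from lemma \ref{lem:conjugacy}. Using $h_nc=c_nh_n$ a bounded number of times, extend $h_n$ outwards into the gaps between the support of $\psi$ and $K_\pm$. There $c_n=c$, so in the time coordinates $h_n$ agrees with elements $E_n^\pm\to\id$ of $\D$. By flexibility one can perturb $t$ in $K_\pm$ so that the resulting conjugacy, normalized to be the identity at the outer end, equals $E_n^\pm$ at the inner end.

Let $t^{(n)}\to t$ be the tuple containing all three perturbations. The three conjugacies fit together to give maps $H_n\to\id$, supported near $0$, with $H_ncH_n^{-1}=w(t^{(n)})a$. Then $(a,H_nb,t^{(n)})$ is a modification of $\rho$, supported in $J$ if $K_\pm$ are close enough to $0$, and it converges to $\rho$.

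Since $a$ is unchanged, $0$ is the only possible fixed point in $J$. If $k=0$, some $t_i^{(n)}$ moves $0$. If $k\ge1$, then $0$ is still fixed. In the orientable case some $t_i^{(n)}$ has multiplicity $k$. In the non-orientable case $[H_nb,a]=w(t^{(n)})=x+2\epsilon x^{2k}+O(x^{2k+1})$, so $H_nb$ has multiplicity at most $k$.
\end{proof}

The second step removes the flat fixed points, which may form an uncountable set.

\begin{Proposition}\label{prop:flat}
Let $J$ be a compact interval whose endpoints are not fixed by $\rho$. Then $\rho$ is a limit of modifications supported in $J$ that have no flat fixed point in $J$. If $\rho$ has a fixed point in $J$, the modifications can be chosen to have one too.
\end{Proposition}

\begin{proof}
Fix $r\ge1$ and $\eta>0$.

\emph{Step 1: the ends.} Let $q$ be the right endpoint of a component of the set of flat fixed points. The claim is that arbitrarily close to $q$ on the right there is an interval $[x',x_+]$ without fixed points, together with a class $\xi_+\ne0$, such that the following holds. For every small $\nu>0$ there is a local action on $(-\infty,x_+]$ without fixed points, which is $\eta$-close to the identity in $C^r$, equals $\rho$ near $x_+$, and equals the translation action of $\nu\xi_+$ on $(-\infty,x']$.

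For a word $\gamma$ let $f_\gamma=\rho(\gamma)-\id$ to the right of $q$, extended smoothly by $0$ to the left. Let $u(x)$ be the maximum of $|f_\gamma(x)|$ over the generators. It does not vanish identically on any interval $(q,q+\epsilon)$. So there is a sequence of points $x_+$ decreasing to $q$ such that
$$u:=u(x_+)=\max_{x\le x_+}u(x)>0.$$
For each fixed word, $|f_\gamma|\le Cu$ on $(-\infty,x_+]$. Also $f_{\gamma_1\gamma_2}(x_+)=f_{\gamma_1}(x_+)+f_{\gamma_2}(x_+)+o(u)$. Along a subsequence, $f_\gamma(x_+)/u$ therefore converges to $\xi(\gamma)$ for a nonzero class $\xi$. Choose the presentation so that $\xi(a)\ne0$.

Let $\sigma=1/(2r)$. The Landau--Kolmogorov inequality on a half-line, $\|f^{(j)}\|_0\le C\|f\|_0^{1-j/N}\|f^{(N)}\|_0^{j/N}$, gives $|f_\gamma^{(j)}|\le C_ju^{1-\sigma/2}$ on $(-\infty,x_+]$ for every $j$. Put $y=(x-x_+)/u^\sigma$ and $h=u^{1-\sigma}$. For $y\in[-6,0]$ the generators take the form
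$$y\mapsto y+hF_\gamma(y),\qquad F_\gamma\to\xi(\gamma)\text{ in }C^\infty.$$
In particular $a$ has no fixed point on this interval, which therefore lies to the right of $q$. It will be $[x',x_+]$.

Use one fixed cut-off function on $[-2,-1]$ to change $a$ to the translation by $h\xi(a)$, and each $t_i$ to the identity, for $y\le-2$. Up to $O(h^2)$, a word in the generators depends linearly on the $F_\gamma$. Originally $w=[b,a]=\id+O(h^2)$, so $w=\id+O(h^2)$ after the cut-off too. By lemma \ref{lem:slow}, $b$ extends to the left so that the relation holds and $b-\id=O(h)$. On $[-4,-3]$ it differs from a translation by $O(h^\infty)$. Rescale so that $a=T_1$ and apply lemma \ref{lem:gluing} inside this interval. After a change smaller in $C^r$ than any power of $u$, the action on $y\le-4$ is, in the coordinate $x$, the translation action of $u\xi_+$. Here $\xi_+$ is bounded and $\xi_+(a)=\xi(a)\ne0$.

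Continue it by $\gamma\mapsto\exp(\xi_+(\gamma)X)$, where $X>0$ passes by a fixed cut-off function from $u\,\partial_x$ on $y\ge-5$ to $\nu\,\partial_x$ on $y\le-11/2$, with $\nu<u$. In the coordinate $x$, the $C^r$ distance of the whole action from the identity is at most $Cu^{1-r\sigma}=Cu^{1/2}$. This proves the claim. The same holds to the left of each component.

\emph{Step 2: the middle.} Fix a compact interval and nonzero classes $\xi_\pm$. The claim is that for small $\nu$ there is a local action on this interval, tending to the identity in $C^r$ as $\nu\to0$, which equals the translation actions of $\nu\xi_\pm$ near the two ends, and whose fixed points are nondegenerate and form a nonempty set.

If $X$ has simple zeros, the fixed points of $\gamma\mapsto\exp(\nu\xi(\gamma)X)$ are these zeros, and they are nondegenerate. Such actions supply the fixed points, and allow $\xi_\pm$ to be multiplied by any nonzero constants. It remains to join multiples of $\xi_-$ and $\xi_+$ without fixed points.

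If $m\ge2$, split $H^1(\Sigma;\R)$ into the values on $(a,b)$ and the values on $t$. Both summands are nonzero. One obtains a local action by letting $(a,b)$ lie in the flow of one vector field and $t$ in the flow of another, with times given by the two components of a class. Switch off one of the fields on a subinterval where the other part of the action has no fixed point, and switch it on again with new times. Finitely many such moves lead from $\xi_-$ to $\xi_+$.

If $m=1$, then $\xi_\pm(t_1)=0$. Choose $a$ in the handle with both $\xi_\pm(a)\ne0$, and normalize so that $\xi_\pm(a)=1$. Put $a=T_\nu$ and $t_1=\exp(\nu^2z\psi)$, where $\psi$ is a bump function with integral $1$ and $z$ is a bounded parameter. Start with $b=T_{\nu\xi_-(b)}$ on the left and extend it by lemma \ref{lem:slow}. The relation gives
$$(b-\id)(x+\nu)-(b-\id)(x)=2\nu^2z\psi(x)+O(\nu^3),$$
so $b-\id$ increases by $2\nu z+O(\nu^2)$ across the support of $\psi$. By the intermediate value theorem, choose $z$ so that $b-\id$ equals $\nu\xi_+(b)$ at a given point beyond this support. Near that point $b=T_{\nu\xi_+(b)}+O(\nu^\infty)$ by lemma \ref{lem:slow}, and lemma \ref{lem:gluing} completes the construction.

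\emph{Step 3.} Each component of the compact set of flat fixed points in $J$ has a neighborhood $(x_-,x_+)\subset J$, with ends as in step 1, on which $\|\rho-\id\|_r<\eta$. Take a finite subcover and merge the intervals that overlap. In each resulting interval the two end pieces are disjoint, since they contain no fixed point and the interval does. Use step 1 on the end pieces and step 2 between them, with $\nu$ small. The resulting modification is $2\eta$-close to $\rho$ in $C^r$ and has the required properties.
\end{proof}

\begin{Lemma}\label{lem:local}
In the setting of lemma \ref{lem:collar}, let $\mathcal O\subset\U$ consist of the foliations whose holonomy has no fixed point in $[-\delta,\delta]$. Then $\mathcal O$ is open and dense in $\U$. Every element of $\U\setminus\mathcal O$ is a limit of foliations with a nondegenerate hyperbolic closed leaf.
\end{Lemma}

\begin{proof}
Openness is clear. Let $\F\in\U$. If $\rho_\F$ fixes every point of $(\delta,2\delta)$, replace $a$ on this interval by a small non-trivial diffeomorphism with compact support; the relation still holds. Do the same on the other side. Then there is an interval $J$ between $[-\delta,\delta]$ and $[-2\delta,2\delta]$ whose endpoints are not fixed. After proposition \ref{prop:flat} is applied, the fixed points in $J$ have finite multiplicity, so there are finitely many. There is at least one if $\F\notin\mathcal O$. Finitely many applications of proposition \ref{prop:finite} make them all nondegenerate, and one more application at each point removes them. Lemma \ref{lem:collar} realizes these modifications by foliations arbitrarily close to $\F$.
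\end{proof}

Removing closed leaves may create new ones of larger area. The last part of the proof deals with this.

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $\mathcal Z_A$ be the set of foliations with a hyperbolic closed leaf of area at most $A$. It is closed by lemma \ref{lem:compactness}. By the same lemma, the set of such leaves of a given $\F\in\mathcal Z_A$ is compact. So there are finitely many collars as in lemma \ref{lem:collar}, such that each of these leaves is a graph through $(-\delta,\delta)$ in one of the collars. By lemma \ref{lem:compactness} again, this remains true for all foliations near $\F$. Near $\F$, the set $\mathcal Z_A$ therefore misses the intersection of finitely many open dense sets $\mathcal O$. Hence $\mathcal Z_A$ is nowhere dense.

Next, suppose the leaf $L$ in lemma \ref{lem:collar} is nondegenerate. Choose $\delta$ and $\U$ so small that the following hold for all $\F\in\U$: one of $a^{\pm1}$ is a strict contraction of an interval $I_0\supset[-\delta,\delta]$ into itself; the generators map $[-\delta,\delta]$ into $I_0$; and every leaf that meets the surface $L$ crosses $[-\delta,\delta]$. A closed leaf meets $I_0$ in a finite set preserved by the contraction, hence in at most one point. If that point is in $[-\delta,\delta]$, it is fixed by all generators. Therefore no closed leaf of a foliation in $\mathcal O$ meets $L$.

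Suppose now that $\bigcup_A\mathcal Z_A$ is dense in a nonempty open set $\U_0$. Shrink $\U_0$ so that its elements are uniformly positively transverse to one vector field $N$. Construct surfaces $L_n$ and nonempty open sets $\U_n\subset\U_{n-1}$ inductively as follows. The set $\U_{n-1}\setminus\mathcal Z_n$ is open and nonempty, so it contains a foliation with a hyperbolic closed leaf. By lemma \ref{lem:local} it contains one with a nondegenerate hyperbolic closed leaf $L_n$, whose area must exceed $n$. By the previous paragraph and lemma \ref{lem:local}, there is a nonempty open set $\U_n\subset\U_{n-1}$ of foliations none of whose closed leaves meets $L_n$.

The surfaces $L_n$ are disjoint and connected. After passing to a subsequence they have the same homology class modulo $2$. For $n>1$, the complement of $L_1\cup L_n$ can then be colored in two colors so that the color changes across both surfaces. Since $L_n$ is connected, its positive side has a single color. So between two consecutive crossings of $L_n$, a flow line of $N$ must cross $L_1$. Cover $Y$ by finitely many flow boxes of $N$. Each flow segment in these boxes meets $L_1$, and hence $L_n$, a bounded number of times. By uniform transversality the areas of the $L_n$ are bounded, which is a contradiction. Hence $\bigcup_A\mathcal Z_A$ is nowhere dense.
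\end{proof}

\begin{proof}[Proof of corollary \ref{cor:hypertaut}]
By Sullivan \cite{Sullivan}, a foliation is taut if and only if some closed 2-form is positive on its leaves, and hypertaut if and only if some exact 2-form is. Both conditions are open. A taut foliation of $Y$ has no sphere or torus leaf, by the theorems of Reeb and Novikov. By theorem \ref{thm:main}, there is an open dense set $\mathcal V$ of taut foliations without closed leaves.

Suppose $\F\in\mathcal V$ has an invariant transverse measure. By Sacksteder's theorems \cite{Sacksteder}, $\F$ has no holonomy and is topologically conjugate to the foliation of a nonsingular closed 1-form. By Tischler's theorem \cite{Tischler}, its leaves are covers, with free abelian deck group, of the fiber of a fibration of $Y$. This fiber has genus at least $2$. A leaf thus has at most two ends and a non-abelian fundamental group, so it is not planar, and it contains two simple closed curves that cross exactly once. A thin transverse annulus over the first curve is foliated by circles. Cut along it and reglue by a small diffeomorphism of the transverse interval, with compact support and with a non-trivial germ fixing the given leaf. The new foliation lies in $\mathcal V$ and has non-trivial holonomy along the second curve. It is therefore hypertaut.
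\end{proof}

\begin{proof}[Proof of corollary \ref{cor:circle}]
Every action is the holonomy of a foliation transverse to the fibers of a circle bundle $Y\to\Sigma$. Such foliations form an open subset of $\Fol(Y)$. On this subset the holonomy map is continuous, and it is open by the construction in lemma \ref{lem:collar}. Finite orbits correspond to closed leaves, which cover $\Sigma$ and so are hyperbolic. The result follows from theorem \ref{thm:main}.
\end{proof}

\section{Technical lemmas}\label{sec:technical}

Lemma \ref{lem:conjugacy} is the conjugacy theorem of Sternberg and Takens with continuous dependence on the map. Lemma \ref{lem:slow} is an elementary estimate for long compositions.

\begin{proof}[Proof of lemma \ref{lem:conjugacy}]
If $k=0$, conjugate by small translations so that $c_n(0)=0$. The formal normal form is reached by a linear scaling and by successive substitutions $x+\gamma_jx^j$, each coefficient being a continuous function of finitely many Taylor coefficients. Since $\Phi(c_n)=\Phi(c)$, there are thus formal conjugacies from $c$ to $c_n$ that converge to the identity coefficient by coefficient. The Taylor map from $C^\infty([-1,1])$ to $\R[[x]]$ is onto by Borel's theorem, hence open. So these series are realized by smooth maps converging to $\id$. One may therefore assume that $c_n-c$ is flat at $0$.

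Work on one side of $0$. Replacing $c$ and $c_n$ by their inverses if necessary, assume $c$ moves points towards $0$. In the time coordinate, $\tau\to+\infty$ as $x\to0$, and $c_n=T_1+e_n$ on a fixed half-line. By Taylor's formula,
\begin{equation}\label{eqn:weighted}
\sup|x|^{-N}|\partial_\tau^je_n|\to0\quad\text{as }n\to\infty,\text{ for all }j,N.
\end{equation}
For large $n$ one has $c_n^i(\tau)\ge\tau+i/2$. The sum $\sum_i|x(\tau+i/2)|^{k+1}$ is bounded, by comparison with $\int|X|\,d\tau=\int|dx|$. Applying \eqref{eqn:composition} along orbits, the derivatives of $c_n^i$ are bounded independently of $i$ and $n$. Hence
$$G_n=\lim_{i\to\infty}T_{-i}\,c_n^i=\id+\sum_{i\ge0}e_n\circ c_n^i$$
is smooth, and $G_n-\id$ also satisfies \eqref{eqn:weighted}. In the coordinate $x$, this says that $G_n-\id$ is flat at $0$ and tends to $0$. Since $G_nc_n=cG_n$, the maps $G_n^{-1}$ on the two sides give $h_n$.
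\end{proof}

\begin{proof}[Proof of lemma \ref{lem:slow}]
Every point of the larger interval is carried into the given subinterval by some $a^{-n}$ with $|n|\le C/h$. Near that point the extension must be $c^nba^{-n}$, and the relation shows that this is well defined. By \eqref{eqn:composition}, the iterates $a^j$ and $c^j$ with $|j|\le C/h$ have bounded derivatives of every order. For $n>0$,
$$c^nba^{-n}-\id=\big(c^nba^{-n}-c^na^{-n}\big)+\sum_{j=0}^{n-1}\big(c^j(ca^{-1})a^{-j}-c^ja^{-j}\big).$$
The first term is $O(h)$ and each term of the sum is $O(h^2)$, so $b-\id=O(h)$. The same bound shows inductively that the orbits involved stay in $I$. The case $n<0$ is symmetric.

Where $a$ and $c$ are the same translation, $f=b-\id$ is periodic with period $O(h)$. Each derivative $f^{(j)}$, $j\ge1$, vanishes somewhere in each period, so $\|f^{(j)}\|_0\le Ch\|f^{(j+1)}\|_0$. Iterating this inequality gives $f'=O(h^\infty)$.
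\end{proof}

\section{An example}\label{sec:example}

This section answers the question of \cite{Zhang} on torus leaves. The idea is that once the holonomy of a torus is flat, the slopes on its two sides can be varied independently.

\begin{Proposition}\label{prop:example}
There is a smooth path of oriented and cooriented taut foliations on a closed 3-manifold, from $\F_0$ to $\F_1$, with the following property. Each $\F_i$ has exactly one closed leaf $\Sigma_i$, this leaf is a nondegenerate torus, and $[\Sigma_0]\ne\pm[\Sigma_1]$. In particular, the number of torus leaves in the class $[\Sigma_0]$ changes from $1$ to $0$.
\end{Proposition}

\begin{proof}
Let $S$ be a sphere with four open discs removed, with coordinates $\theta_1,\dots,\theta_4\in\R/\Z$ on its oriented boundary circles. Choose a closed 1-form $\eta$ on $S$ that equals $d\theta_i$ near the first two circles and $-d\theta_i$ near the last two. On $M=S\times\R/\Z$, with fiber coordinate $z$, put $\alpha_s=dz+s\eta$ for $s\in[-1,1]$.

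Form $Y$ by joining the first two boundary tori with a copy of $T^2\times[-1,1]$, and the last two with another copy. In coordinates $(p,q,x)$ on either copy, glue by $(\theta,z)=(p,q)$ at $x=-1$ and by $(\theta,z)=(q,p)$ at $x=1$. Exchanging the coordinates reverses orientation, so $Y$ is orientable. Let $\Sigma_0$ and $\Sigma_1$ be the tori $x=0$ in the two copies. Their union does not separate $Y$, so their classes are linearly independent.

At the ends of the first copy, $\alpha_s$ equals $\alpha^-=dq+s\,dp$ and $\alpha^+=dp+s\,dq$. For the second copy replace $s$ by $-s$. Extend $\alpha_s$ over each copy by
$$\phi(x)\,dx+f(x)\,\alpha^\pm\qquad\text{for }\pm x\ge0.$$
Here $\phi\ge0$ is positive at $0$ and vanishes near $\pm1$, while $f$ vanishes to infinite order at $0$, is positive elsewhere, and equals $1$ near $\pm1$. These forms are nonsingular and integrable. They define a smooth path of foliations having $\Sigma_0$ and $\Sigma_1$ as leaves.

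For $s=-1$ one has $\alpha^+=-\alpha^-$ in the first copy and $\alpha^+=\alpha^-$ in the second. So in both copies the form is $\phi\,dx+g(x)\alpha^+$. In the first, deform $g$ linearly to a function with the sign of $x$ and a simple zero at $0$, keeping it fixed near $\pm1$. This makes $\Sigma_0$ nondegenerate. In the second, deform $g$ linearly to $1$, which removes the leaf $\Sigma_1$. Call the result $\F_0$. Every leaf other than $\Sigma_0$ enters $M$, where it covers $S$, and so it spirals onto $\Sigma_0$. Thus $\Sigma_0$ is the only closed leaf. For $s=1$ the two copies exchange roles, and the same deformations give $\F_1$. Concatenate and reparametrize the three paths.

It remains to check that each foliation in the path is taut. Let $W$ be the complement of those $\Sigma_i$ that are leaves. Every point of $W$ lies on a closed transversal, namely a fiber of $M$ or a circle in a torus $x=\mathrm{const}$. So the classes of points that can be joined in both directions by positive transversals are open in $W$. Since $W$ is connected, there is only one class. A short positive arc through any point of a torus leaf therefore extends to a closed transversal.
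\end{proof}

\end{document}
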